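\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\co}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{On computing $p$-class groups of $p$-extensions in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Gauss, Shanks and Lagarias, the $2$-class group of a quadratic field can be computed in expected polynomial time once the discriminant has been factored. We prove the same for the $p$-class group of any subfield of a Galois $p$-extension of bounded degree of a fixed number field. This covers cyclic fields of degree $p$, towers of quadratic extensions, and pure fields of $p$-power degree. No unproved hypothesis is used. We also extract $p$-th roots of ideal classes, decide the existence of a unit of norm $-1$, and compute the orders of $2^m$-Selmer groups of quadratic twists of an elliptic curve.
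\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. For a number field $F$, write $\Delta_F$ for its discriminant, $\Cl_F$ for its class group and $A_F$ for the $p$-primary part of $\Cl_F$. Genus theory gives access to $A_F$ when $F$ is built from cyclic extensions of degree $p$. We ask whether the whole of $A_F$ can then be found in time polynomial in $\log|\Delta_F|$. The following is known.
\begin{enumerate}
\item[(i)] For quadratic $F$ and $p=2$ the answer is yes, given the factorization of $\Delta_F$ and allowing random choices. Gauss extracted square roots of classes by reducing ternary forms, Shanks \cite{Shanks} used this to find $A_F$, and Lagarias \cite{Lagarias} proved the polynomial bound. See also Bosma and Stevenhagen \cite{BS}.
\item[(ii)] For cyclic extensions of degree $p$, Gras \cite{Gras73,Gras17} determines $A_F$ by iterating Chevalley's ambiguous class argument \cite{Chevalley}. Each round calls for solutions of norm equations, and no polynomial bound on the running time is given.
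\item[(iii)] The unconditional algorithms for the full class group take a power of $|\Delta_F|$ steps \cite{Lenstra}. Under the generalized Riemann hypothesis there are subexponential algorithms \cite{Buchmann,BPW}, and polynomial quantum algorithms \cite{Hallgren}. Norm relations \cite{BFHP} reduce many Galois fields to their subfields, where the general algorithms are still needed.
\end{enumerate}
To our knowledge the question was open even for cyclic cubic fields with $p=3$ and for the fields $\Q(\sqrt[4]{a})$ with $p=2$. We answer it in every fixed degree.

Besides $p$, fix a number field $k$ and an integer $d$. Call $F$ \emph{admissible} if $[F:\Q]\le d$ and $F$ lies in a Galois extension of $k$ of $p$-power degree. Such a field is \emph{given} by the multiplication table of an integral basis and the list of primes dividing $\Delta_F$. We say that a task is done \emph{efficiently} if it is done by a probabilistic algorithm whose output is always correct and whose expected running time is polynomial in the length of the input. The polynomial may depend on $p$, $k$ and $d$.

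\begin{thm}\label{thm:main}
Given an admissible field $F$, one can efficiently compute ideals $\fa_1,\dots,\fa_t$ and the orders of their classes, such that $A_F=\langle[\fa_1]\rangle\times\dots\times\langle[\fa_t]\rangle$.
\end{thm}

The choice $k=\Q$ covers the cyclic fields of degree $p$ and, for $p=2$, all towers of quadratic extensions of degree at most $d$. The choice $k=\Q(\zeta_{p^s})$ covers the pure fields $\Q(\sqrt[p^s]{a})$, given the factorization of $a$. The list of ramified primes cannot be dispensed with unless squarefree integers can be factored efficiently, because the classes of order $2$ of an imaginary quadratic field reveal the factors of its discriminant.

The algorithm does not find the class number. Nevertheless it yields an analogue of Gauss's square root algorithm in the full class group.

\begin{thm}\label{thm:roots}
Given an admissible field $F$ and an ideal $\fa$ of $F$, one can efficiently express the $p$-primary component of $[\fa]$ in terms of the $[\fa_i]$. One can also efficiently decide whether $[\fa]$ is a $p$-th power in $\Cl_F$, and find a $p$-th root if it is. No factorization of $\fa$ is needed.
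\end{thm}

Nor does the algorithm find fundamental units. It finds them modulo $p$-th powers.

\begin{thm}\label{thm:units}
Given an admissible field $F$, one can efficiently compute elements of $F^\times$ which generate the image of $\co_F^\times$ in $F^\times/F^{\times p}$.
\end{thm}

This extends the theorem of Lagarias \cite{Lagarias} on the negative Pell equation to higher degree.

\begin{cor}\label{cor:pell}
Let $F$ be given as above, of degree at most $d$. If $F$ is a tower of quadratic extensions of $\Q$, or is Galois over $\Q$ with nilpotent group, then one can efficiently decide whether $F$ has a unit of norm $-1$.
\end{cor}

The method also applies to higher descents. For explicit approaches to these, see \cite{CFOSS,SD}.

\begin{thm}\label{thm:selmer}
Fix an elliptic curve $E/\Q$ and an integer $m\ge1$. Given a squarefree integer $D$ and its factorization, one can efficiently compute the order of the $2^m$-Selmer group of the quadratic twist $E_D$.
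\end{thm}

We follow the filtration of Chevalley and Gras, but apply it to the torsion subgroup of the Arakelov class group. This group accounts for the unknown units, and lattice reduction as in \cite{Schoof} keeps its elements small. The obstruction to each step is a central simple algebra over the \emph{fixed} field $k$. It comes with an order of known discriminant, so we can split it by the method of Ivanyos, R\'onyai and Schicho \cite{IRS} without factoring any new integer.

Section 2 explains how to compute in this torsion group. Theorems~\ref{thm:main} and \ref{thm:roots} are proved in Section 3, and the results on units and Selmer groups in Section 4.

\section{Preliminaries and computation with radicals}

Here we define the groups in which the algorithm works. We then show how to add their elements and how to find all relations among them.

The word \emph{bounded}, and every $O$-constant, refers to a bound depending only on $p$, $k$ and $d$. Replacing $k$ by its normal closure, we assume that $k/\Q$ is Galois. Let $K$ be the normal closure of $Fk$ over $\Q$, and put
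\[\Gamma=\Gal(K/\Q),\qquad G=\Gal(K/k),\qquad n=|G|.\]
Each conjugate of $F$ lies in a Galois $p$-extension of $k$. Hence $G$ is a $p$-group of bounded order.

We use freely the standard polynomial-time algorithms for finitely generated abelian groups, number fields and ideals \cite{Lenstra}. Given an order and a prime $\ell$, one can efficiently make the order maximal at $\ell$ and find the prime ideals above $\ell$ \cite{BL}. The order generated by $\co_k$ and the conjugates of $\co_F$ is maximal outside $\Delta_F\Delta_k$. So we may suppose that $\co_K$, $\Gamma$ and the ramified prime ideals are known. Let $L$ bound the length of all these data and of the ideal $\fa$ below. Then $\log|\Delta_K|=O(L)$. For every number field $M$, Minkowski's bound gives
\begin{equation}\label{eq:h}
|\Cl_M|\le \zeta_M(2)\,|\Delta_M|\le 2^{[M:\Q]}|\Delta_M|.
\end{equation}

All Euclidean lattices below have bounded rank. The LLL algorithm \cite{LLL}, applied to a rational approximation of the metric, therefore lists a bounded set containing all vectors whose length is at most a bounded multiple of the minimum.

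\subsection{Radicals}
Let $M$ be a subfield of $K$, and $\mu_M$ its group of roots of unity. We write the group $I_M$ of fractional ideals and the group $P_M=M^\times/\mu_M$ \emph{additively}, and regard them as subgroups of $I_K$ and $P_K$. The principal ideal map extends to a map $\dv$ from $V_M=P_M\otimes\Q$ to $I_M\otimes\Q$. Put
\[\Lambda_M=\{v\in V_M:\dv v\in I_M\},\qquad T_M=\Lambda_M/P_M.\]
The map $v\mapsto[\dv v]$ gives an exact sequence
\begin{equation}\label{eq:T}
0\longrightarrow \co_M^\times\otimes\Q/\Z\longrightarrow T_M\longrightarrow \Cl_M\longrightarrow0 .
\end{equation}
It splits as a sequence of abelian groups, since the first term is divisible.

For Theorem~\ref{thm:roots} we need a variant. Let $U$ be a group of automorphisms of $M$, and let $\fa\in I_M$. Put
\[P=P_M\oplus\Z[U],\qquad V=P\otimes\Q,\qquad \partial(v,\xi)=\dv v+\xi\fa,\qquad \Lambda=\partial^{-1}(I_M),\]
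and define $T=T_M(U,\fa)=\Lambda/P$. The second coordinate maps $T$ to $\Q[U]/\Z[U]$ with kernel $T_M$. By \eqref{eq:h} and \eqref{eq:T}, we have $\log|T[p]|=O(L)$.

An element $v\in V_M$ is stored as a formal $\Q$-linear combination of elements of $M^\times$. An element of $\Lambda$ is always stored together with its image under $\partial$. For an embedding $\tau:M\to\mathbb C$, let $\lambda_\tau$ be the linear form on $V_M$ extending $f\mapsto\log|\tau f|$. We can approximate its values to any precision. For $\fb=\sum b_\fp\fp\in I_M\otimes\Q$, put $\deg\fb=\sum b_\fp\log N\fp$ and $\|\fb\|=\sum|b_\fp|\log N\fp$. The product formula reads $\sum_\tau\lambda_\tau(v)=\deg\dv v$. The \emph{height} of $v$ is
\[\|v\|=\|\dv v\|+\sum_\tau|\lambda_\tau(v)|.\]
The coordinates of $f\in M^\times$ in the integral basis have length $O(L+\|f\|)$. We call $(v,\xi)\in\Lambda$ \emph{reduced} if the coefficients of $\xi$ lie in $[0,1)$ and $\|v\|=O(L)$, with the constant provided by the next proof.

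\begin{lem}\label{lem:reduce}
Let $(v,\xi)\in\Lambda$. In time polynomial in $L$, the stored length, $\|v\|$ and the absolute values of the coefficients of $\xi$, one can

$(1)$ find a reduced element of $(v,\xi)+P$;

$(2)$ decide whether $(v,\xi)\in P$, and if so find an element of $M^\times$ representing $v$.
\end{lem}

\begin{proof}
(1) Subtract an element of $\Z[U]$ to bring the coefficients of $\xi$ into $[0,1)$, and let $\fb=\partial(v,\xi)$. Then $\|\dv v-\fb\|=O(L)$. The map $f\mapsto(e^{\lambda_\tau(v)}\tau f)_\tau$ embeds the inverse of $\fb$ as a lattice of covolume $e^{O(L)}$. So we can find $f\ne0$ with $\fb+\dv f$ integral and $\lambda_\tau(v+f)\le O(L)$ for every $\tau$. Now
\[0\le\|\fb+\dv f\|=\deg(\fb+\dv f)=\sum_\tau\lambda_\tau(v+f)+O(L).\]
Hence $\|\fb+\dv f\|$ and all $|\lambda_\tau(v+f)|$ are $O(L)$, and $(v+f,\xi)$ is reduced.

(2) We may assume $\xi\in\Z[U]$. Then $\mathfrak c=\dv v$ is a known ideal. Give it the norm $\max_\tau e^{-\lambda_\tau(v)}|\tau f|$. By the product formula its nonzero elements have norm at least $1$, and a representative of $v$ has norm exactly $1$. So we can list boundedly many candidates $f$. Keep those with $\dv f=\mathfrak c$. If $s$ is a common denominator of the coefficients of $v$, then $s(v-f)$ is represented by a unit. A unit of bounded degree is either a root of unity or has some $|\lambda_\tau|$ above a fixed positive constant. Thus approximations to $s\lambda_\tau(v-f)$ decide whether $v=f$.
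\end{proof}

We can therefore add, apply automorphisms and test equality in $T$ and in $T_M$. We reduce after every operation, and form multiples by repeated doubling, so heights do not accumulate. All formal combinations are taken over one list of field elements, closed under conjugation, and with one common denominator. An operation appends boundedly many elements of length $O(L)$ to the list, and lengthens the coefficients by $O(1)$ bits. So polynomially many operations take polynomial time.

\subsection{Relations}
The next lemma is the abelian case of the subgroup chain method of \cite{FHL}.

\begin{lem}\label{lem:chain}
Let $\Z^t=Y_0\supset Y_1\supset\dots\supset Y_s$ be subgroups with each index $[Y_{j-1}:Y_j]$ bounded. Given membership tests for the $Y_j$, one can find a basis of $Y_s$ in time polynomial in $s$ and $t$, counting each test as one step.
\end{lem}

\begin{proof}
Suppose that the Hermite basis of $Y_{j-1}$ is known. Its entries have $O(j)$ bits. Starting from $0$, add basis vectors to the coset representatives found so far, and test differences for membership in $Y_j$, until no new coset appears. This determines the map $Y_{j-1}\to Y_{j-1}/Y_j$, and hence its kernel.
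\end{proof}

\begin{lem}\label{lem:descent}
Let $U$ be a subgroup of $\Gamma$, let $M=K^U$, and let $\iota:T_M\to T_K^U$ be the natural map.

$(1)$ The kernel of $\iota$ has bounded order and is killed by $|U|$. Given $x\in T_K^U$, one can efficiently list $\iota^{-1}(x)$.

$(2)$ Given $x_1,\dots,x_t\in T_K^U$, one can efficiently compute $\{a\in\Z^t:\sum a_ix_i\in\iota(T_M)\}$.
\end{lem}

\begin{proof}
(1) Let $v$ be a reduced representative of $x$. Lemma~\ref{lem:reduce} gives the cocycle $c_\sigma=(\sigma-1)v\in P_K$ explicitly. Call an element of $(v+P_K)\cap V_M$ a \emph{descent} of $x$. Since $V_M=V_K^U$, the descents are the elements $v-b$ for which $b\in K^\times$ and $\sigma b/b$ reduces to $c_\sigma$ modulo $\mu_K$. There are boundedly many cocycles $U\to K^\times$ reducing to $c$. By Hilbert's Theorem 90, each has the form $\sigma b/b$ with $b$ unique up to $M^\times$, and $b$ is found by linear algebra. Thus we can list the descents modulo $P_M$.

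A descent $w$ lies in $\Lambda_M$ if and only if, for every prime $\fp$ of $M$ ramified in $K$, the coefficient of $\fp$ in $\dv w\in I_M\otimes\Q$ is an integer. This gives $\iota^{-1}(x)$. Finally, if $w\in P_K\cap V_M$, then $|U|w=N_{K/M}w\in P_M$.

(2) Number the ramified primes of $M$. Let $Y_{j+1}$ consist of the $a$ for which $\sum a_ix_i$ has a descent with integral coefficients at the first $j$ of them. Part (1) gives membership tests. The quotient $\Z^t/Y_1$ embeds in $H^1(U,P_K)\subset H^2(U,\mu_K)$, so it has bounded order. In the group of pairs $(a,w)$ with $w$ a descent of $\sum a_ix_i$, integrality at one prime defines a subgroup of index at most $|U|$. Projecting to $\Z^t$, we get $[Y_j:Y_{j+1}]\le|U|$ for $j\geq1$. Now apply Lemma~\ref{lem:chain}.
\end{proof}

\begin{prop}\label{prop:relations}
Let $T$ be $T_K$, $T_K(G,\fa)$ or $T_F$. Given a power $q$ of $p$ and $x_1,\dots,x_t\in T[q]$, one can efficiently compute $\{a\in\Z^t:\sum a_ix_i=0\}$.
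\end{prop}

\begin{proof}
Suppose first that all $x_i$ lie in $T_K^G[p]$. By Lemma~\ref{lem:descent} we may restrict to the $a$ with $\sum a_ix_i\in\iota(T_k)$. These sums lie in $\iota(T_k[pn])$, which has bounded order because $k$ is fixed. So Lemma~\ref{lem:chain} finds the relations.

Next let $T=T_K$. We compute the kernel of the $G$-map $\varphi:(\Z/q)[G]^t\to T_K$ defined by the $x_i$. Let $R\subset\ker\varphi$ be a known submodule, at first zero. By linear algebra we compute
\[R'=\{y: py\in R\text{ and }(\sigma-1)y\in R\text{ for all }\sigma\in G\}.\]
Then $\varphi(R')\subset T_K^G[p]$, so the first case gives $R'\cap\ker\varphi$. If this is larger than $R$, we replace $R$ by it. Otherwise $\ker\varphi=R$, because a $p$-group acting on a nonzero finite abelian $p$-group fixes an element of order $p$. There are at most $nt\log_pq$ replacements.

For $T_K(G,\fa)$, first restrict to the $a$ for which the second coordinate of $\sum a_ix_i$ vanishes. These sums lie in $T_K$. For $T_F$, first find the relations among the images in $T_K$. The true relations have bounded index among these by Lemma~\ref{lem:descent}, so Lemma~\ref{lem:chain} applies.
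\end{proof}

Consequently, from generators of a finite $p$-subgroup of $T$ and a power of $p$ killing it, we obtain a decomposition into $O(L)$ cyclic groups. We also obtain the coordinates of any given element of the subgroup, and the action of any automorphism preserving it.

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:roots}}

We begin with the central simple algebras that will occur. The first lemma is due to Ivanyos, R\'onyai and Schicho \cite{IRS}; see also \cite{CFOSS}. We include the argument to make clear that it involves no factoring.

\begin{lem}[Ivanyos--R\'onyai--Schicho]\label{lem:irs}
Given a $k$-algebra $\mathcal A$ isomorphic to $\mathrm M_n(k)$ and a maximal order $\mathcal M$ of $\mathcal A$, one can find a minimal left ideal of $\mathcal A$ in polynomial time.
\end{lem}

\begin{proof}
Let $J$ be a nonzero left ideal which is not minimal. Then $\mathcal B=\End_{\mathcal A}(J)$ is isomorphic to $\mathrm M_s(k)$ with $2\le s\le n$, and $\mathcal N=\End_{\mathcal M}(\mathcal M\cap J)$ is a maximal order in it \cite[\S21]{Reiner}. It suffices to find a nonzero singular element of $\mathcal B$. Its image is a smaller left ideal, and we repeat at most $n$ times.

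For each infinite place $w$ of $k$, find an isomorphism $\mathcal B\otimes_k k_w\cong\mathrm M_s(k_w)$. This asks for a real solution of boundedly many equations of bounded degree in boundedly many unknowns. An algebraic solution of polynomial length is found in polynomial time \cite[Chapter 13]{BPR}. The sum of the squared absolute values of all matrix entries now makes $\mathcal N$ a Euclidean lattice. A nonsingular element of $\mathcal N$ has length at least $1$, since its determinant is a nonzero algebraic integer.

On the other hand, $\mathcal N=\End_{\co_k}(X)$ for some $\co_k$-lattice $X\subset\prod_wk_w^s$, by the Skolem--Noether theorem. Scale $X$ to covolume $1$. Then $X^*=\Hom_{\co_k}(X,\co_k)$ has bounded covolume. By Minkowski's theorem there are nonzero $x\in X$ and $y\in X^*$ of bounded length. So $\mathcal N$ contains the singular element $x\otimes y$, of bounded length.

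Compute an LLL-reduced basis of $\mathcal N$. If its first vector is singular, we are done. Otherwise the minimum of $\mathcal N$ is bounded below, and we search through the vectors of bounded length.
\end{proof}

We write $\delta c(\sigma,\tau)=c_\sigma+\sigma c_\tau-c_{\sigma\tau}$ for the coboundary of a $1$-cochain of $G$, and use the same symbol in multiplicative notation.

\begin{lem}\label{lem:split}
Suppose given a $2$-cocycle $f:G\times G\to K^\times$ with $f(1,1)=1$, and ideals $\fe_\sigma\in I_K$ with $\dv f=\delta\fe$. Then the class of $f$ in the Brauer group of $k$ is split at every place unramified in $K$. One can efficiently decide at which other places it is split. If it is split everywhere, one can efficiently find $b_\sigma\in K^\times$, of polynomial length, with $f=\delta b$.
\end{lem}

\begin{proof}
Form the crossed product $\mathcal A=\bigoplus_\sigma Kt_\sigma$, where $t_\sigma x=\sigma(x)t_\sigma$ and $t_\sigma t_\tau=f(\sigma,\tau)t_{\sigma\tau}$. In multiplicative notation, the hypothesis shows that $\bigoplus_\sigma\fe_\sigma^{-1}t_\sigma$ is an order. The reduced trace form pairs its $\sigma$-component only with its $\sigma^{-1}$-component. This pairing is isomorphic to the trace pairing $\fe_\sigma^{-1}\times\fe_\sigma\to\co_k$. So the discriminant of the order is the $n$-th power of the discriminant of $K/k$. It follows that $\mathcal A$ is split at the unramified finite places. It is split at the unramified infinite places because $K$ splits it.

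A maximal order containing a given order can be computed efficiently from the factorization of the discriminant of that order \cite{IR,BHJ}. Here that factorization is known. The algebra is nonsplit exactly at those finite places which divide the discriminant of the maximal order \cite[\S32]{Reiner}. At a ramified real place, with complex conjugation $\sigma$, splitting is decided by the sign of $f(\sigma,\sigma)$.

If $\mathcal A$ is split everywhere, then $\mathcal A\cong\mathrm M_n(k)$ by the Albert--Brauer--Hasse--Noether theorem. Lemma~\ref{lem:irs} gives a minimal left ideal. It has dimension $n$ over $k$, so it equals $Ky$ for any of its nonzero elements $y$. Define $b_\sigma$ by $t_\sigma y=b_\sigma y$. Computing $t_\sigma t_\tau y$ in two ways gives $\sigma(b_\tau)b_\sigma=f(\sigma,\tau)b_{\sigma\tau}$.
\end{proof}

Until the end of the proof of Proposition~\ref{prop:torsion}, the letters $P$, $V$, $\Lambda$ and $T$ refer to $T_K(G,\fa)$. The main step is a constructive form of the ambiguous class argument.

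\begin{prop}\label{prop:step}
There is a bounded power $C$ of $p$ with the following property. Suppose given a power $q$ of $p$ and generators of a $G$-stable subgroup $H\subset T[q]$. Then one can efficiently compute generators of a $G$-stable subgroup $H'\subset T[Cq]$ which contains
\[\{x\in T: px\in H\text{ and }(\sigma-1)x\in H\text{ for all }\sigma\in G\}.\]
\end{prop}

\begin{proof}
Let $\Lambda_H$ be the inverse image of $H$ in $\Lambda$. We use the exact sequence
\[H^1(G,P)\longrightarrow H^1(G,\Lambda_H)\longrightarrow H^1(G,H)\longrightarrow H^2(G,P).\]
Since $\Z[G]$ is free, $H^i(G,P)=H^i(G,P_K)$ for $i\ge1$.

\emph{Step 1: the cocycles of $H$ which come from $\Lambda_H$.}
By Proposition~\ref{prop:relations} we can compute generators $z_1,\dots,z_t$ of the group $Z^1(G,H)$ of cocycles. For $z\in Z^1(G,H)$, choose reduced representatives $c_\sigma$ of its values, with $c_\sigma=0$ whenever $z_\sigma=0$. Then $\delta c$ takes values in $P$. Its $\Z[G]$-component is a cocycle with bounded coefficients. After changing the $c_\sigma$ by bounded elements of $\Z[G]$, we may assume that this component is zero. Lemma~\ref{lem:reduce} now gives the values of $\delta c$ as elements of $K^\times/\mu_K$ of length $O(L)$.

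Call a $2$-cocycle $f$ with values in $K^\times$ a \emph{lift} of $z$ if $f(1,1)=1$ and $f$ reduces to $\delta c$ modulo $\mu_K$. There are boundedly many lifts, and we can list them. Their classes are exactly the preimages in $H^2(G,K^\times)$ of the image of $z$ in $H^2(G,P_K)$. Every lift satisfies $\dv f=\delta\fe$ with $\fe_\sigma=\partial c_\sigma$. So Lemma~\ref{lem:split} applies to it.

Number the places of $k$ ramified in $K$. Let $Y_{j+1}$ consist of the $a\in\Z^t$ for which $\sum a_iz_i$ has a lift which is split at the first $j$ of them. We can test membership in each $Y_j$. The quotient $\Z^t/Y_1$ embeds in $H^3(G,\mu_K)$. Consider the group of pairs $(a,\beta)$, where $\beta$ is the class of a lift of $\sum a_iz_i$. Splitting at one place defines a subgroup of index at most $n$ in it. Hence $[Y_j:Y_{j+1}]\le n$ for $j\ge1$. Lemma~\ref{lem:chain} gives a basis of the last group $Y$ of the chain. By Lemma~\ref{lem:split}, $Y$ consists exactly of the $a$ for which $\sum a_iz_i$ maps to zero in $H^2(G,P)$.

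\emph{Step 2: generators of $H^1(G,\Lambda_H)$.}
Let $z$ run through $0$ and the cocycles given by the basis of $Y$. For every lift $f$ of $z$ which is split everywhere, find $b$ with $f=\delta b$, and put $c'=c-b$. Then $c'$ is a cocycle with values in $\Lambda_H$ which reduces to $z$. The heights of its values are bounded by a polynomial in $L$ alone.

These cocycles generate $H^1(G,\Lambda_H)$. Indeed, modulo their span every class comes from $H^1(G,P_K)$. Lift a cocycle with values in $P_K$ to a cochain $b'$ with values in $K^\times$ and $b'_1=1$. Then $\delta b'$ is a lift of $z=0$ which is split everywhere, so it equals one of the $\delta b$ above. By Hilbert's Theorem 90, $b'/b$ is a coboundary. Thus $b'$ has the same class as $b=-c'$.

\emph{Step 3: from cocycles to radicals.}
Let $h=|\Cl_k|$. For $\mathfrak d\in I_k$, the principal ideal $h\mathfrak d$ has a generator whose conjugates have the same size up to a bounded factor, because $k$ is fixed. Lattice reduction finds such a generator. Dividing it by $h$, we obtain $g(\mathfrak d)\in V_k$ with
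\[\dv g(\mathfrak d)=\mathfrak d,\qquad h\,g(\mathfrak d)\in P_k,\qquad \|g(\mathfrak d)\|=O(1+\|\mathfrak d\|).\]
Let $c'$ be a cocycle from Step 2. Let $-\fb$ be the greatest common divisor of the ideals $\partial c'_\tau$ for $\tau\in G$. From $\sigma c'_\tau=c'_{\sigma\tau}-c'_\sigma$ we get $(\sigma-1)\fb=\partial c'_\sigma$. Put
\[y(c')=\frac1n\Bigl(g(N_{K/k}\fb)-\sum_{\tau\in G}c'_\tau\Bigr).\]
Then
\begin{equation}\label{eq:y}
\partial y(c')=\fb,\qquad(\sigma-1)y(c')=c'_\sigma,\qquad nh\,y(c')\in\Lambda_H .
\end{equation}
In particular $y(c')\in\Lambda$.

\emph{Step 4: the invariant radicals.}
Let $\Sigma$ consist of the prime ideals of $k$ ramified in $K$, together with a fixed set of primes generating $\Cl_k$. For $\fq\in\Sigma$ with ramification index $e_\fq$, put $y_\fq=g(\fq)/e_\fq$. Then $y_\fq\in\Lambda^G$ and $nh\,y_\fq\in P$. Let $u_1,\dots,u_r$ be fundamental units of $k$. Put $\nu=\sum_{\sigma\in G}\sigma$ and $u_0=(-g(N_{K/k}\fa),\nu)$. Then $u_0,\dots,u_r$ is a $\Q$-basis of the kernel of $\partial$ on $V^G=V_k\oplus\Q\nu$. Since $I_K^G$ is generated by $\dv P_k$ and the $\partial y_\fq$, we have
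\begin{equation}\label{eq:inv}
\Lambda^G=P_k+\sum_{\fq\in\Sigma}\Z y_\fq+\sum_{i=0}^r\Q u_i .
\end{equation}
Moreover, if $u=\sum a_iu_i$ lies in $P$, then $nha_i\in\Z$ for all $i$. To see this, note that $a_0\in\Z$ and $nu=\nu u\in P_k\oplus\Z\nu$. So $nh(u-a_0u_0)$ is an element of $P_k$ with trivial divisor.

Let $H''\subset T$ be generated by $H$ and the classes of all the elements
\[y(c'),\qquad y_\fq,\qquad u_i/(pn^2h^2q).\]
By \eqref{eq:y} it is $G$-stable and killed by $pn^2h^3q$. Let $H'$ be its $p$-primary part, which we obtain by multiplying the generators by the prime-to-$p$ part of $h^3$. Take for $C$ the $p$-part of $pn^2h^3$.

Now let $x\in T$ satisfy $px\in H$ and $(\sigma-1)x\in H$ for all $\sigma$, and let $v\in\Lambda$ represent $x$. Then $\sigma\mapsto(\sigma-1)v$ is a cocycle with values in $\Lambda_H$. By Step 2 and \eqref{eq:y}, we have $v\in\Lambda_H+\sum\Z y(c')+\Lambda^G$. By \eqref{eq:inv}, there is $u=\sum a_iu_i$ with
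\[v-u\in\Lambda_H+\sum\Z y(c')+\sum\Z y_\fq .\]
It follows that $pnhq\,u\in P$, and so $pn^2h^2q\,a_i\in\Z$. Thus $x\in H''$. As $x$ has $p$-power order, $x\in H'$.
\end{proof}

\begin{prop}\label{prop:torsion}
For $q=p^m$, one can compute generators of $T[q]$, $T_K[q]$ and $T_F[q]$ in expected time polynomial in $L$ and $m$.
\end{prop}

\begin{proof}
Put $H_0=0$ and $H_{i+1}=H_i'$, so that $H_i\subset T[C^i]$. Let $\mathfrak m$ be the ideal of $\Z[G]$ generated by $p$ and all $\sigma-1$. By induction, $H_i$ contains every element of $T$ killed by $\mathfrak m^i$. Since $G$ is a $p$-group, the augmentation ideal of $\mathbb F_p[G]$ is nilpotent, and therefore $\mathfrak m^n\subset p\Z[G]$. Hence $T[q]\subset H_{nm}$.

After each round we use Proposition~\ref{prop:relations} to return to $O(L)$ reduced generators. Each round then involves a number of operations in $T$, and of calls to Lemma~\ref{lem:split}, which is polynomial in $L$ and $m$. Every field element appended to our list has length bounded by a polynomial in $L$ alone. Each new generator lengthens the formal coefficients by $O(m)$ bits. So the $nm$ rounds take expected polynomial time. Linear algebra in $H_{nm}$ gives $T[q]$ and its subgroup $T_K[q]$.

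Let $U=\Gal(K/F)$. We compute $T_K[q]^U$ by Proposition~\ref{prop:relations}, and generators of its inverse image in $T_F$ by Lemma~\ref{lem:descent}. This inverse image contains $T_F[q]$ and is killed by $|U|q$. Pass to its $p$-primary part and apply Proposition~\ref{prop:relations} once more.
\end{proof}

From now on, $q$ is a power of $p$ with $\log q=O(L)$ which exceeds the bound \eqref{eq:h} for both $F$ and $K$. Let $Q$ be $q$ times the $p$-part of $[K:F]$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:T}, the $p$-primary part of $T_F$ is the direct sum of the divisible group $\co_F^\times\otimes\Q_p/\Z_p$ and a copy of $A_F$. The latter is killed by $Q$. So $v\mapsto[\dv v]$ induces an isomorphism
\begin{equation}\label{eq:A}
T_F[Q^2]\big/\,Q\,T_F[Q^3]\cong A_F .
\end{equation}
Propositions~\ref{prop:torsion} and \ref{prop:relations}, with $\fa$ trivial, decompose the left side into cyclic groups. The divisors of reduced representatives of their generators are the ideals $\fa_i$.
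\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Regard $\fa$ as an ideal of $K$, and let $T=T_K(G,\fa)$. We first show that $T[Q^2]$ contains an element with second coordinate $-1/Q$. The prime-to-$p$ part of $\Cl_K$ is divisible by $Q$, so $[\fa+Q\mathfrak c]\in A_K$ for some $\mathfrak c\in I_K$. Since \eqref{eq:T} splits, there is $v\in\Lambda_K$ with $\dv v=\fa+Q\mathfrak c$ and $Qv\in P_K$. Then $(v/Q,-1/Q)$ represents such an element.

By Proposition~\ref{prop:torsion} and linear algebra we can find one, with a representative $(v',-1/Q)$ such that $\|v'\|=O(L)$. The pair $(N_{K/F}v',-[K:F]/Q)$ defines an element of $T_F(1,\fa)$ killed by $Q^2$. Its second coordinate has exact denominator $q$. So a suitable multiple $x$ has a representative $(w,-1/q)$ with
\begin{equation}\label{eq:w}
\|w\|=O(L),\qquad Q^2w\in P_F,\qquad \fb:=\dv w-\fa/q\in I_F .
\end{equation}
The element $qx$ lies in $T_F[Q^2]$, and its image in $A_F$ is $\alpha=[\fa]+q[\fb]$. We compute $qx$ by repeated doubling, and express $\alpha$ in terms of the $[\fa_i]$ by means of \eqref{eq:A}.

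Now $[\fa]=\alpha-q[\fb]$, and $q[\fb]$ has order prime to $p$. So $\alpha$ is the $p$-primary component of $[\fa]$. The class $[\fa]$ is divisible by $p$ if and only if $\alpha=p\alpha'$ for some $\alpha'\in A_F$. In that case $\alpha'-(q/p)[\fb]$ is a root. An ideal in this class is found by repeated doubling and the usual reduction of ideals.
\end{proof}

\section{Units and Selmer groups}

In Section 4.1 we read off the units from the divisible part of $T_F$. In Section 4.2 we allow denominators at finitely many primes, and apply this to elliptic curves.

\subsection{Units modulo $p$-th powers}

\begin{proof}[Proof of Theorem~\ref{thm:units}]
By \eqref{eq:T}, the group $Q\,T_F[pQ]$ is the $p$-torsion of $\co_F^\times\otimes\Q/\Z$. It consists of the classes of $\varepsilon/p$ with $\varepsilon$ a unit. Compute reduced representatives $v_i$ of a set of generators. Each $pv_i$ lies in $P_F$ and has height $O(L)$, so Lemma~\ref{lem:reduce} gives a representative $f_i\in F^\times$. Then $f_i\in\varepsilon_iF^{\times p}$, where the units $\varepsilon_i$ generate $\co_F^\times/\mu_F\co_F^{\times p}$. We output the $f_i$ and a generator of $\mu_F$.
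\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pell}]
A tower of quadratic extensions is admissible for $p=2$ and $k=\Q$. It has a unit of norm $-1$ if and only if one of the elements given by Theorem~\ref{thm:units} has negative norm. A Galois field with nilpotent group has odd degree over such a tower $F_0$. By taking norms, and by inclusion, we see that it has a unit of norm $-1$ if and only if $F_0$ does.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:selmer}}
Bounds may now depend on $E$ and $m$. Take $p=2$, $e=2^m$, $k=\Q(E[e])$ and $F=K=k(\sqrt D)$. The factorization of $D$ gives $\co_K$. We enlarge $q$ so that $e\mid q$. Let $N$ be the conductor of $E$, and let $S$ be the set of places of $\Q$ dividing $2ND\infty$. Let $K(S,e)\subset K^\times/K^{\times e}$ be the group of classes whose valuations outside $S$ are divisible by $e$.

\begin{lem}\label{lem:KS}
One can efficiently compute generators of $K(S,e)$ and, in terms of them, a presentation of the $\Gamma$-module $K(S,e)/\mu_K$.
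\end{lem}

\begin{proof}
Let $\fp$ be a prime of $K$ above $S$. Apply \eqref{eq:w} with $\fa=\fp$, and multiply by $q/e$ in $T_K(1,\fp)$. We obtain $w_\fp\in V_K$ of height $O(L)$, such that $Q^2w_\fp\in P_K$ and $\dv w_\fp-\fp/e$ is a known ideal.

Let $W\subset V_K/P_K$ be generated by $T_K[Q^2]$ and the $w_\fp$. Its elements can be written uniquely as $x+\sum a_\fp w_\fp$, with $x\in T_K[Q^2]$ and $0\le a_\fp<e$. The classes of $ew_\fp$ and of $\sigma w_\fp-w_{\sigma\fp}$, for $\sigma\in\Gamma$, lie in $T_K[Q^2]$. So Propositions~\ref{prop:torsion} and \ref{prop:relations} give a presentation of the $\Gamma$-module $W$.

If $f\in K(S,e)$, then the class of $f/e-\sum\mathrm{ord}_\fp(f)w_\fp$ lies in $T_K[Q^2]$. Hence $f\mapsto f/e$ identifies $K(S,e)/\mu_K$ with $W[e]$. Every element of $W[e]$ has a representative $v$ of polynomial height, and Lemma~\ref{lem:reduce} writes $ev$ as an element of $K^\times$.
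\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:selmer}]
Put $X=E_D[e]$, and let $H^1_S\subset H^1(\Q,X)$ be the group of classes unramified outside $S$. The Selmer group $\Sel$ consists of those classes in $H^1_S$ which lie in the image of $E_D(\Q_v)/e$ for all $v\in S$. The field $K$ contains $\mu_e$ and $\Q(X)$. So restriction to $K$ gives a map
\[\rho:H^1_S\longrightarrow B=K(S,e)\otimes\Hom(\mu_e,X).\]
By inflation and restriction, its image has bounded index in $B^\Gamma$. Let $B'\subset B$ be the group of elements which are $\Gamma$-invariant modulo the image of $\mu_K\otimes\Hom(\mu_e,X)$. Then $\rho(H^1_S)$ has bounded index in $B'$. Lemma~\ref{lem:KS} gives generators $\beta_1,\dots,\beta_t$ of $B'$.

Let $\beta=\sum a_i\beta_i$. After reducing the $a_i$ modulo $e$, it is given by two elements of $K^\times$ of polynomial length. Adjoin their $e$-th roots to $K$, and let $K_\beta$ be the normal closure over $\Q$. It has bounded degree and is unramified outside $S$. Every class in $\rho^{-1}(\beta)$ comes from a cocycle of $\Gal(K_\beta/\Q)$, so we can list $\rho^{-1}(\beta)$.

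To test the local condition at $v\in S$, we need generators of $E_D(\Q_v)/e$. Suppose that $v\nmid2N\infty$, so that $v\mid D$. As $v$ is odd, this group is generated by points of $2$-power order. Some element of inertia acts on $E_D[2^\infty]$ as $-1$, so these points lie in $E_D[2]$. The remaining places do not depend on $D$. Write $E_D$ as $Dy^2=\phi(x)$. For each of these places and each class of $D$ in $\Q_v^\times/\Q_v^{\times2}$, choose once and for all rational $x$-coordinates of points representing $E_D(\Q_v)/e$. This is possible because $eE_D(\Q_v)$ is open.

In both cases we have boundedly many algebraic points of bounded degree and polynomial length. Adjoin their $e$-division points to $K_\beta$, take the normal closure, and compute the decomposition group of a place above $v$. The local condition is then a comparison of cocycles on a group of bounded order.

Finally, number the places in $S$. Let $Y_{j+1}$ consist of the $a\in\Z^t$ for which $\sum a_i\beta_i$ has a preimage satisfying the first $j$ local conditions. The groups $H^1(\Q_v,X)$ have bounded order, so the successive indices are bounded. Lemma~\ref{lem:chain} gives the lattice $Y$ of all $a$ with $\sum a_i\beta_i\in\rho(\Sel)$. Let $R\subset Y$ be the lattice of relations among the $\beta_i$. It has bounded index in the lattice of relations modulo $\mu_K$, which is known by Lemma~\ref{lem:KS}. Membership in $R$ is tested by extracting $e$-th roots in $K$, so Lemma~\ref{lem:chain} gives $R$ as well. The case $\beta=0$ gives $\Sel\cap\ker\rho$. We output
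\[|\Sel|=[Y:R]\cdot|\Sel\cap\ker\rho|.\qedhere\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy. Algorithms in Real Algebraic Geometry, 2nd ed. Springer, 2006.

\bibitem{BFHP} J.-F. Biasse, C. Fieker, T. Hofmann and A. Page. Norm relations and computational problems in number fields. J. London Math. Soc. 105 (2022), 2373--2414.

\bibitem{BHJ} W. Bley, T. Hofmann and H. Johnston. Computation of lattice isomorphisms and the integral matrix similarity problem. Forum Math. Sigma 10 (2022), e87.

\bibitem{BPW} K. de Boer, A. Pellet-Mary and B. Wesolowski. Rigorous methods for computational number theory. Preprint, 2025.

\bibitem{BS} W. Bosma and P. Stevenhagen. On the computation of quadratic $2$-class groups. J. Th\'eor. Nombres Bordeaux 8 (1996), 283--313.

\bibitem{Buchmann} J. Buchmann. A subexponential algorithm for the determination of class groups and regulators of algebraic number fields. S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990, 27--41.

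\bibitem{BL} J. Buchmann and H.W. Lenstra. Approximating rings of integers of number fields. J. Th\'eor. Nombres Bordeaux 6 (1994), 221--260.

\bibitem{Chevalley} C. Chevalley. Sur la th\'eorie du corps de classes dans les corps finis et les corps locaux. J. Fac. Sci. Univ. Tokyo 2 (1933), 365--476.

\bibitem{CFOSS} J.E. Cremona, T.A. Fisher, C. O'Neil, D. Simon and M. Stoll. Explicit $n$-descent on elliptic curves III. Algorithms. Math. Comp. 84 (2015), 895--922.

\bibitem{FHL} M. Furst, J. Hopcroft and E. Luks. Polynomial-time algorithms for permutation groups. Proc. 21st FOCS (1980), 36--41.

\bibitem{Gras73} G. Gras. Sur les $\ell$-classes d'id\'eaux dans les extensions cycliques relatives de degr\'e premier $\ell$. Ann. Inst. Fourier 23 (1973), no. 3, 1--48.

\bibitem{Gras17} G. Gras. Invariant generalized ideal classes -- structure theorems for $p$-class groups in $p$-extensions. Proc. Indian Acad. Sci. Math. Sci. 127 (2017), 1--34.

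\bibitem{Hallgren} S. Hallgren. Fast quantum algorithms for computing the unit group and class group of a number field. Proc. 37th STOC (2005), 468--474.

\bibitem{IR} G. Ivanyos and L. R\'onyai. Finding maximal orders in semisimple algebras over $\Q$. Comput. Complexity 3 (1993), 245--261.

\bibitem{IRS} G. Ivanyos, L. R\'onyai and J. Schicho. Splitting full matrix algebras over algebraic number fields. J. Algebra 354 (2012), 211--223.

\bibitem{Lagarias} J.C. Lagarias. On the computational complexity of determining the solvability or unsolvability of the equation $X^2-DY^2=-1$. Trans. Amer. Math. Soc. 260 (1980), 485--508.

\bibitem{LLL} A.K. Lenstra, H.W. Lenstra and L. Lov\'asz. Factoring polynomials with rational coefficients. Math. Ann. 261 (1982), 515--534.

\bibitem{Lenstra} H.W. Lenstra. Algorithms in algebraic number theory. Bull. Amer. Math. Soc. 26 (1992), 211--244.

\bibitem{Reiner} I. Reiner. Maximal Orders. Academic Press, 1975.

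\bibitem{Schoof} R. Schoof. Computing Arakelov class groups. Algorithmic Number Theory, MSRI Publ. 44, Cambridge Univ. Press, 2008, 447--495.

\bibitem{Shanks} D. Shanks. Gauss's ternary form reduction and the $2$-Sylow subgroup. Math. Comp. 25 (1971), 837--853.

\bibitem{SD} P. Swinnerton-Dyer. $2^n$-descent on elliptic curves for all $n$. J. London Math. Soc. 87 (2013), 707--723.

\end{thebibliography}
\end{document}
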